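# Congruence relations for the torsion cohomology of ball quotients

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Let $X$ be a compact unitary Shimura variety of signature $(n-1,1)$, with $n\ge 3$. Its complex points form a finite union of arithmetic quotients of the ball of dimension $n-1$. With coefficients of characteristic zero, its first cohomology is well understood. For varieties attached to hermitian forms it is spanned by theta lifts from $U(1)$ ([GR], [BMM]), and the Albanese variety has complex multiplication ([MR]). The proofs rest on the classification of automorphic representations, which says nothing about torsion classes.

With torsion coefficients the known results are mainly vanishing theorems. Emerton and Gee [EG] treat $U(2,1)$ under hypotheses on the associated Galois representation. Caraiani and Scholze [CS] and Koshikawa [Kos] show that a system of Hecke eigenvalues which is generic at an auxiliary prime occurs only in the middle degree. Boyer shows that the Satake parameters of any other system contain a geometric progression, one prime at a time ([Bo1]); for irreducible Galois representations see [Bo2]. These results leave open which systems of eigenvalues, and which Galois representations, can occur outside the middle degree.

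In this paper we settle this question in degree one, for every prime $p$, every level, and every inner form. Let $\varepsilon$ denote the mod $p$ cyclotomic character. We prove that each system of Hecke eigenvalues in $H^1(X,\overline{\mathbb F}_p)$ belongs to a Galois representation
$$\chi\oplus\psi\oplus\psi\varepsilon^{-1}\oplus\dots\oplus\psi\varepsilon^{2-n}$$
with characters $\chi$ and $\psi$, as is the case for a theta series. For surfaces, all other systems therefore occur only in the middle degree and carry no torsion, whether or not they are irreducible. We also prove that the Galois group acts on the corresponding part of $H^1(X,\mathbb Z/p^e)$ through an abelian quotient, unless the system has the shape of that of a one dimensional automorphic representation. This extends the theorem of Murty and Ramakrishnan to torsion classes.

In higher degrees our results are partial. For $i<n/2$ we show that all Galois constituents of $H^i(X,\overline{\mathbb F}_p)$ are characters, and that such a character accounts for $n-i$ of the $n$ Satake parameters. For $i\geq 2$ we do not show that the other $i$ parameters come from a Galois representation.

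Everything is deduced from a refinement of the Eichler–Shimura relation. The usual relation ([Wed]) says that Frobenius is a root of the Hecke polynomial. We show that on $H^i$ the Hecke polynomial is divisible by
$$(t-\mathrm{Frob})(t-\ell\,\mathrm{Frob})\cdots(t-\ell^{\,n-i-1}\mathrm{Frob}).$$
As in [Bo1], the affineness of the Newton strata is used to restrict a class to a stratum of dimension $i$. On that stratum the relation becomes an identity between zero cycles. Neither the trace formula nor the existence of Galois representations is used.

Section 1 fixes notation and formulates the problem. Section 2 contains an elementary lemma on finite correspondences. In Section 3 we prove the congruence relations, including a version at parahoric level. Section 4 draws the consequences modulo $p$. In the last section the parahoric relation is used to show that Frobenius elements are central.

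## 1. The problem

Let $E$ be a CM field. Let $B$ be a central simple $E$-algebra of dimension $n^2$, $n\geq 3$, with a positive involution of the second kind. We fix a PEL datum as in [Kot] §5 whose underlying module is $B$. Let $G$ be its similitude group and $Z$ the centre of $G$.

The signature is the function $r$ on $\mathrm{Hom}(E,\overline{\mathbb Q})$ such that the $\tau$-part of the Lie algebra of the abelian varieties has dimension $n\,r(\tau)$. Thus $r(\tau)+r(\bar\tau)=n$. Throughout we **assume** that $G^{\rm der}$ is anisotropic, and that there are a CM type $\Phi$ and a $\tau_0\in\Phi$ with
$$r(\tau_0)=1,\qquad r(\tau)=0\quad\text{for }\tau\in\Phi\setminus\{\tau_0\}.$$
Every commensurability class of cocompact arithmetic lattices in $SU(n-1,1)$ arises in this way.

Let $M$ be the reflex field and $\Gamma:=\mathrm{Gal}(\overline{\mathbb Q}/M)$. Since $n\geq3$, the group $\Gamma$ is the stabilizer of the pair $(\Phi,\tau_0)$. If $\Phi$ comes from an imaginary quadratic subfield, as in [HT], then $M=\tau_0(E)$.

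For a neat compact open subgroup $K\subseteq G(\mathbb A_f)$ let $X$ be the moduli space of level $K$. It is smooth and projective over $M$. We fix a prime $p$, put $\mathbb F:=\overline{\mathbb F}_p$, and let $\Lambda$ be either $\mathbb Z/p^e$ or $\mathbb F$. The cohomology of a variety in characteristic zero always means its geometric étale cohomology.

We fix a finite set of primes $\Sigma$, containing $2$ and $p$, such that for $\ell\notin\Sigma$ the datum is unramified, $K$ is hyperspecial, and the integral model of [Kot] is smooth and projective. Let $\mathbb T$ be the tensor product of the integral spherical Hecke algebras at all $\ell\notin\Sigma$. A prime $\mathfrak l$ of $M$ is called *good* if it has degree one and its residue characteristic $\ell$ is not in $\Sigma$. The good primes have density one.

Let $\mathfrak l$ be good, and choose an embedding $\overline{\mathbb Q}\subseteq\overline{\mathbb Q}_\ell$ inducing it. We obtain a geometric Frobenius element $\mathrm{Frob}_{\mathfrak l}\in\Gamma$, with $\varepsilon(\mathrm{Frob}_{\mathfrak l})=\ell^{-1}$, and a model $\mathcal X$ over $\mathbb Z_\ell$ with universal abelian scheme $A$.

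The decomposition group fixes $\tau_0$ and $\Phi$. Hence the place $w$ of $E$ induced by $\tau_0$ has $E_w=\mathbb Q_\ell$, and the set $\Phi_\ell$ of places induced by $\Phi$ is disjoint from its conjugate. Accordingly
$$A[\ell^\infty]=A^+\times A^-,\qquad A^+=\prod_{u\in\Phi_\ell}A[u^\infty],$$
with $A^-$ dual to $A^+$. The factors of $A^+$ with $u\ne w$ are étale. By Morita equivalence $A[w^\infty]=\mathcal G^n$, where $\mathcal G$ is an $\ell$-divisible group of dimension one and height $n$.

Let $x$ be a point of $\mathcal X$ with values in some scheme. For a finite flat subgroup $C\subseteq\mathcal G_x[\ell]$ we let $y_C(x)$ be the target of the $\ell$-power quasi-isogeny from $x$ which preserves polarization and level structure, and which on $A^+$ is the isogeny with kernel $C^n$. Dividing by $A^-[\ell]$ defines an automorphism $S$ of $\mathcal X$.

On $H^i(X,\Lambda)$ we then have the operator $S$ and the operators $U_j$, $0\le j\le n$, given by the correspondences
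$$x\longmapsto\sum_{\#C=\ell^j}y_C(x).$$
They lie in $\mathbb T$. The operator $S$ comes from a central element of
$$G(\mathbb Q_\ell)=\mathbb Q_\ell^\times\times\prod_{u\in\Phi_\ell}GL_n(E_u).$$
The operator $U_j$ is the double coset of $\mathrm{diag}(\ell,\dots,\ell,1,\dots,1)^{\pm1}$, with $j$ entries $\ell$, in the factor at $w$. The sign depends on conventions and plays no role. The *Hecke polynomial* is
$$H_{\mathfrak l}(t):=\sum_{j=0}^n\mu_j\,S^jU_j\,t^{n-j},\qquad \mu_j:=(-1)^j\ell^{j(j-1)/2}.$$

**Lemma 1.1:** *There is a continuous homomorphism $\delta:\Gamma\to Z(\mathbb Q)\backslash Z(\mathbb A_f)/(K\cap Z(\mathbb A_f))$ such that $\delta(\mathrm{Frob}_{\mathfrak l})$ acts on $H^i(X,\Lambda)$ as $S^nU_n$ for every good $\mathfrak l$.*

Proof: The function $r$ is a cocharacter of $\mathrm{Res}_{E/\mathbb Q}\mathbb G_m$. It is defined over $M$, and it factors through $Z$ because $r(\tau)+r(\bar\tau)$ is constant. Its norm is a homomorphism $\mathrm{Res}_{M/\mathbb Q}\mathbb G_m\to Z$. This sends the uniformizer $\ell\in M_{\mathfrak l}^\times$ to the element $z\in Z(\mathbb Q_\ell)$ whose component at the place induced by $\tau$ is $\ell^{r(\tau)}$. On the other hand, $S^nU_n$ is given by dividing $A$ by the kernel of $z$. Since $M$ is totally imaginary, the assertion follows from class field theory.

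By a *system of eigenvalues* we mean a ring homomorphism $\lambda:\mathbb T\to\mathbb F$. A subscript $\lambda$ denotes the generalized eigenspace, and a subscript $\mathfrak m$ the localization at $\mathfrak m:=\ker\lambda$. We say that $\lambda$ is *of theta type* if there are continuous characters $\chi,\psi:\Gamma\to\mathbb F^\times$ such that, for every good $\mathfrak l$, the polynomial $\lambda(H_{\mathfrak l})$ is the characteristic polynomial of $\mathrm{Frob}_{\mathfrak l}$ on
$$\rho_\lambda:=\chi\oplus\psi\oplus\psi\varepsilon^{-1}\oplus\dots\oplus\psi\varepsilon^{2-n}.$$
This is the shape of the parameter of a theta lift from $U(1)$ to $U(n)$. It is a condition on eigenvalues only, and does not assert that any class lifts to characteristic zero. The problem is whether every $\lambda$ which occurs in $H^1(X,\mathbb F)$ is of theta type.

**Remark 1.2:** *If $\lambda$ occurs in $H^i(X,\mathbb F)$, then a system $\lambda^\vee$ occurs in $H^{2n-2-i}(X,\mathbb F)$ which is of theta type if and only if $\lambda$ is.*

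Proof: Under Poincaré duality the double coset of $g$ is adjoint to that of $g^{-1}$. This defines $\lambda^\vee$. The adjoints of $S$ and $U_j$ are $S^{-1}$ and $U_{n-j}U_n^{-1}$. Hence the roots of $\lambda^\vee(H_{\mathfrak l})$ are the $\ell^{n-1}/a$, where $a$ runs over the roots of $\lambda(H_{\mathfrak l})$. This replaces $(\chi,\psi)$ by $(\chi^{-1}\varepsilon^{1-n},\psi^{-1}\varepsilon^{-1})$.

## 2. Sums of morphisms

Correspondences have to act on the cohomology of singular schemes, and we may not divide by their degrees. The following form of the usual transfer construction is sufficient.

Let $\pi:Y\to T$ be a finite surjective morphism of noetherian schemes. Let $P$ be a finite group which acts on $Y$ over $T$, transitively on each geometric fibre. A look at stalks shows that
$$\Lambda_T=(\pi_*\Lambda_Y)^P .$$
Let $X'$ be a separated scheme, and let $\xi=\sum_a n_af_a$ be a $P$-invariant formal $\mathbb Z$-linear combination of morphisms $f_a:Y\to X'$.

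Choose a closed subscheme $D\subseteq T\times X'$ through which all $(\pi,f_a)$ factor, and whose projection $q:D\to T$ is finite. The union of the images will do. The map of sheaves
$$\sum_a n_a(\pi,f_a)^*:\ q_*\Lambda_D\longrightarrow\pi_*\Lambda_Y\tag{$*$}$$
has its image in the $P$-invariants. So we may define
$$\xi^*:\ H^i(X',\Lambda)\longrightarrow H^i(D,\Lambda)=H^i(T,q_*\Lambda_D)\longrightarrow H^i(T,\Lambda).$$

This map does not depend on $D$ and is additive in $\xi$. It is compatible with base change in $T$ and with composition with morphisms $X'\to X''$. Suppose that $\pi$ is a $P$-torsor, that $f$ factors through $Y/P'$ for a subgroup $P'$, and that $\xi$ is the sum of the $[P:P']$ translates of $f$. Then $\xi^*$ is the pull back to $Y/P'$ followed by the trace.

**Lemma 2.1:** *Suppose that the schemes and morphisms above are of finite type over an algebraically closed field. If the zero cycle $\sum_a n_a[f_a(y)]$ vanishes for every closed point $y$ of $Y$, then $\xi^*=0$.*

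Proof: At a closed point of $T$ the stalks in $(*)$ are the spaces of $\Lambda$-valued functions on the fibres of $q$ and $\pi$. The map sends a function $s$ to the function $y\mapsto\sum_an_a\,s(\pi(y),f_a(y))$, which is zero by assumption. Hence $(*)$ is the zero map.

## 3. The congruence relations

In this section we fix a good prime $\mathfrak l$. Let $\overline{\mathcal X}$ be the fibre of $\mathcal X$ over $\overline{\mathbb F}_\ell$, and let $\mathrm{Fr}$ be its Frobenius endomorphism. We have $H^i(X,\Lambda)=H^i(\overline{\mathcal X},\Lambda)$, and $\mathrm{Frob}_{\mathfrak l}$ acts as $\mathrm{Fr}^*$.

For $0\le h\le n-1$ let $\overline{\mathcal X}^{(h)}$ be the reduced locally closed subscheme on which the étale quotient of $\mathcal G$ has height $h$. By Serre–Tate theory the deformations of a point of $\overline{\mathcal X}$ are those of $\mathcal G$, so the local results of [HT] II.1–2 and III.4 apply. We recall:

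– The scheme $\overline{\mathcal X}^{(h)}$ is smooth of pure dimension $h$. It is affine. In the setting of [HT] this is due to Ito [Ito]. In general these strata are the Ekedahl–Oort strata, since $\mathcal G[\ell]$ is determined by $h$ at a geometric point, and the Ekedahl–Oort strata of a proper Shimura variety of our type are affine ([Box], [GK]).

– The Drinfeld bases $\alpha:\mathbb F_\ell^n\to\mathcal G[\ell]$ are classified by a finite flat $\mathcal X$-scheme $\mathcal Y$ with an action of $GL_n(\mathbb F_\ell)$. Its generic fibre is the $GL_n(\mathbb F_\ell)$-torsor of full level $w$. Over an algebraically closed field of characteristic $\ell$, a Drinfeld basis is the same as a surjection from $\mathbb F_\ell^n$ onto the group of points of $\mathcal G[\ell]$.

– For each subspace $W\subseteq\mathbb F_\ell^n$ there is a unique finite flat subgroup $C_W\subseteq\mathcal G[\ell]$ over $\mathcal Y$ for which $\alpha|_W$ is a full set of sections. It has order $\ell^{\dim W}$.

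We obtain morphisms $y_W:=y_{C_W}:\mathcal Y\to\mathcal X$, which are permuted by $GL_n(\mathbb F_\ell)$. The structure map is $y_0$.

For a subgroup $P\subseteq GL_n(\mathbb F_\ell)$ we put $\mathcal X_P:=\mathcal Y/P$. Its generic fibre comes from a moduli space $X_P$ over $M$. Let $T_i\subseteq\overline{\mathcal X}_P$ be the preimage of the closed set $\bigcup_{h\le i}\overline{\mathcal X}^{(h)}$.

**Lemma 3.1:** *The restriction map $H^i(\overline{\mathcal X}_P,\Lambda)\to H^i(T_i,\Lambda)$ is injective.*

Proof: Over $\overline{\mathcal X}^{(h)}$ the surjections from $\mathbb F_\ell^n$ onto the étale quotient of $\mathcal G[\ell]$ form a finite étale scheme $Q_h$. The preimage $V_h$ of $\overline{\mathcal X}^{(h)}$ in $\overline{\mathcal X}_P$ is universally homeomorphic to $Q_h/P$, which is smooth and affine of pure dimension $h$. Artin's vanishing theorem and Poincaré duality give $H^j_c(V_h,\Lambda)=0$ for $j<h$. The complement of $T_i$ is stratified by the $V_h$ with $h>i$. Hence its $H^i_c$ vanishes.

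We put $\varphi:=S^{-1}\circ\mathrm{Fr}$, and use the same letter for the operator $S^{-1}\mathrm{Frob}_{\mathfrak l}$ on cohomology.

**Lemma 3.2:** *Let $W\subseteq\mathbb F_\ell^n$ have dimension $m$. Let $y$ be an $\overline{\mathbb F}_\ell$-point of $\mathcal Y$ above $\overline{\mathcal X}^{(h)}$, where $h<m$. Then*
$$\sum_{W'\subseteq W}\mu_{\dim W'}\,\big[\varphi^{\,m-\dim W'}(y_{W'}(y))\big]=0 .$$

Proof: Write $y=(x,\alpha)$. The Frobenius isogeny of an abelian variety multiplies the polarization by $\ell$, and it is an isomorphism on the étale factors of $A^+$. Hence $\varphi=y_C$, where $C$ is the kernel of Frobenius on $\mathcal G$.

The group $C_{W'}$ is the product of the étale group $\alpha(W')$ and a connected group of order $\ell^a$, where $a=\dim W'-\dim\alpha(W')$. Since $\mathcal G$ has dimension one, the connected factor is the kernel of the $a$-th power of Frobenius. Therefore $y_{W'}(y)=\varphi^a(y_{\alpha(W')}(x))$, and
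$$\varphi^{\,m-\dim W'}(y_{W'}(y))=\varphi^{\,m-\dim\alpha(W')}(y_{\alpha(W')}(x)).$$

This point depends only on $\alpha(W')$, that is, only on $W'+N$, where $N:=W\cap\ker\alpha$. We have $N\neq0$ because $m>h$. So it suffices to see that
$$\sum_{W'+N=W''}\mu_{\dim W'}=0$$
for each subspace $W''$ with $N\subseteq W''\subseteq W$. Now $\mu_{\dim W'}$ is the value $\mu(0,W')$ of the Möbius function of the lattice of subspaces of $W''$. The required identity is Weisner's theorem: in a finite lattice, and for $b\ne\hat 0$, the sum of $\mu(\hat0,c)$ over all $c$ with $c\vee b=\hat1$ vanishes ([Sta] Cor. 3.9.3 and Ex. 3.10.2).

**Proposition 3.3:** *Let $\mathcal W$ be a $P$-stable set of subspaces of $\mathbb F_\ell^n$ of dimension $m$, and put*
$$\xi_j:=\sum_{W\in\mathcal W}\ \sum_{W'\subseteq W,\ \dim W'=j}y_{W'} .$$
*For $i<m$ and any $c\in H^i(X,\Lambda)$ we have*
$$\sum_{j=0}^m\mu_j\,\xi_j^*(\varphi^{m-j}c)=0\qquad\text{in }H^i(X_P,\Lambda).$$

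Proof: Let $O$ be the strict henselization of $\mathbb Z_\ell$. Since $\mathcal X$ is smooth and proper,
$$H^i(X,\Lambda)=H^i(\mathcal X_O,\Lambda)=H^i(\overline{\mathcal X},\Lambda).$$
The construction of Section 2 applies to $\mathcal Y_O\to\mathcal X_{P,O}$ and commutes with base change. So the class in question comes from a class in $H^i(\mathcal X_{P,O},\Lambda)$. By proper base change this group is $H^i(\overline{\mathcal X}_P,\Lambda)$.

By Lemma 3.1 it remains to see that the class vanishes on $T_i$. There it is $\xi^*c$ for
$$\xi=\sum_{W\in\mathcal W}\sum_{W'\subseteq W}\mu_{\dim W'}\ \varphi^{\,m-\dim W'}\circ y_{W'},$$
and $\xi^*=0$ by Lemmas 3.2 and 2.1.

**Theorem 3.4:** *Let $0\le i\le n-1$, and let $R$ be the commutative ring of endomorphisms of $H^i(X,\Lambda)$ generated by $\mathbb T$ and $\mathrm{Frob}_{\mathfrak l}$. In $R[t]$ the polynomial $H_{\mathfrak l}(t)$ is divisible by*
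$$\prod_{s=0}^{n-i-1}\big(t-\ell^s\,\mathrm{Frob}_{\mathfrak l}\big).$$

Proof: Write $F:=\mathrm{Frob}_{\mathfrak l}$, and let ${a\brack b}$ be the number of $b$-dimensional subspaces of $\mathbb F_\ell^a$. We apply Prop. 3.3 to $P=GL_n(\mathbb F_\ell)$ and the set of all subspaces of dimension $m$. Then $\xi_j^*={n-j\brack m-j}U_j$. After multiplying by $S^m$ we obtain
$$R_m:=\sum_{j=0}^m\mu_j{n-j\brack m-j}S^jU_jF^{m-j}=0\qquad\text{for } i<m\le n .$$

Put $Q_b(t):=\prod_{s=0}^{b-1}(t-\ell^sF)$. We have the standard identity
$$t^a=\sum_{b=0}^a{a\brack b}F^{a-b}Q_b(t).$$
(By homogeneity it suffices to check it for $F=1$ and $t=\ell^N$. In that case it counts the linear maps $\mathbb F_\ell^a\to\mathbb F_\ell^N$ according to their kernels.) Inserting it into the definition of $H_{\mathfrak l}$ gives
$$H_{\mathfrak l}(t)=\sum_{b=0}^nR_{n-b}\,Q_b(t).$$
The terms with $b<n-i$ vanish, and all the others are divisible by $Q_{n-i}(t)$.

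## 4. Eigenvalues and Galois constituents modulo $p$

Let $\Gamma_1\subseteq\Gamma$ be the kernel of $\varepsilon$. The quotient $\Gamma/\Gamma_1$ is cyclic.

**Theorem 4.1:** *Let $i<n/2$. Then:*

*i. every irreducible $\Gamma$-subquotient of $H^i(X,\mathbb F)$ is one dimensional;*

*ii. if the character $\psi$ is a subquotient of $H^i(X,\mathbb F)_\lambda$, then $\lambda(H_{\mathfrak l})$ is divisible by $\prod_{s=0}^{n-i-1}(t-\ell^s\psi(\mathrm{Frob}_{\mathfrak l}))$ for every good $\mathfrak l$.*

Proof: Put $H:=H^i(X,\mathbb F)_\lambda$, and let $a$ be an eigenvalue of $\mathrm{Frob}_{\mathfrak l}$ on $H$. Since $\mathrm{Frob}_{\mathfrak l}$ commutes with $\mathbb T$, there is a corresponding eigenvector on which $\mathbb T$ acts through $\lambda$. By Thm. 3.4 the polynomial $\prod_{s<n-i}(t-\ell^sa)$ therefore divides $\lambda(H_{\mathfrak l})$. This proves ii.

Now let $g\in\Gamma_1$. By Chebotarev's theorem, $g$ acts on $H$ and on the $p$-th roots of unity in the same way as some $\mathrm{Frob}_{\mathfrak l}$. Then $\ell\equiv1 \bmod p$. So every eigenvalue of $g$ on $H$ is a root of $\lambda(H_{\mathfrak l})$ of multiplicity at least $n-i>n/2$. There is only one such root. Hence $g$ acts on $H$ as a scalar times a unipotent operator.

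The finite image $\Delta$ of $\Gamma_1$ in $GL(H)$ is thus a $p$-group modulo scalars. It is therefore nilpotent, and is the product of its Sylow $p$-subgroup and a group of scalars. This Sylow subgroup is normal in the image of $\Gamma$, so it acts trivially on any irreducible subquotient. Hence $\Gamma_1$ acts on such a subquotient by scalars. Since $\Gamma/\Gamma_1$ is cyclic, $\Gamma$ acts on it through an abelian group. This proves i.

**Theorem 4.2:** *Every system of eigenvalues which occurs in $H^0(X,\mathbb F)$ or in $H^1(X,\mathbb F)$ is of theta type.*

Proof: Since $n\ge3$, Thm. 4.1 applies in both degrees. The groups $\Gamma$ and $Z(\mathbb A_f)$ commute with each other and with $\mathbb T$. So there is a nonzero class on which $\mathbb T$ acts through $\lambda$, the group $Z(\mathbb A_f)$ through a character $\omega$, and $\Gamma$ through a character $\psi$. For every good $\mathfrak l$ we then have
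$$\lambda(H_{\mathfrak l})=(t-b_{\mathfrak l})\prod_{s=0}^{n-2}\big(t-\ell^s\psi(\mathrm{Frob}_{\mathfrak l})\big)$$
with some $b_{\mathfrak l}\in\mathbb F$. By Lemma 1.1 the product of all roots is $\ell^{n(n-1)/2}\,\omega(\delta(\mathrm{Frob}_{\mathfrak l}))$. It follows that $b_{\mathfrak l}=\chi(\mathrm{Frob}_{\mathfrak l})$ for
$$\chi:=(\omega\circ\delta)\,\psi^{1-n}\varepsilon^{1-n}.$$

**Corollary 4.3:** *Suppose that $\lambda$ is not of theta type. Then:*

*i. $H^i(X,\mathbb F_p)_{\mathfrak m}=0$ for $i\le1$ and for $i\ge2n-3$, and $H^2(X,\mathbb Z_p)_{\mathfrak m}$ is torsion free;*

*ii. if $n=3$ then $H^*(X,\mathbb Z_p)_{\mathfrak m}$ is torsion free and concentrated in degree $2$.*

Proof: The systems with kernel $\mathfrak m$ are the conjugates of $\lambda$ under $\mathrm{Aut}(\mathbb F)$, and none of them is of theta type. So the vanishing follows from Thm. 4.2 and Remark 1.2. The remaining assertions follow from the exact sequences
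$$0\to H^i(X,\mathbb Z_p)/p\to H^i(X,\mathbb F_p)\to H^{i+1}(X,\mathbb Z_p)[p]\to0 .$$

## 5. Complex multiplication

Thm. 4.1 describes only the semisimplification of the Galois action. To control the action itself in degree one we use Prop. 3.3 at parahoric level.

We call a monic polynomial of degree $n$ over $\mathbb F$ a *progression with ratio* $q$ if its roots are $a,qa,\dots,q^{n-1}a$ for some $a$. For a good prime $\mathfrak l$ let $\mathbb T_{\mathfrak l}\subseteq\mathbb T$ be the subring generated by $S$ and the $U_j$.

**Lemma 5.1:** *Suppose that $\lambda(H_{\mathfrak l})$ is not a progression with ratio $\ell$. Then there is an element $a_{\mathfrak l}\in\mathbb T_{\mathfrak l}$ with $\lambda(a_{\mathfrak l})\neq0$ which annihilates every $\mathbb T_{\mathfrak l}[z]$-module on which $H_{\mathfrak l}(t)=\prod_{s=0}^{n-1}(t-\ell^sz)$.*

Proof: Let $R'$ be the quotient of the polynomial ring $\mathbb T_{\mathfrak l}[z]$ obtained by equating the coefficients in this identity. It is finite over $\mathbb T_{\mathfrak l}$, since $H_{\mathfrak l}(z)=0$ in it. By assumption $\lambda$ does not extend to $R'$, so the fibre of $R'$ at $\mathfrak m\cap\mathbb T_{\mathfrak l}$ is zero. The assertion now follows from Nakayama's lemma.

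**Proposition 5.2:** *Let $H:=H^1(X,\mathbb Z/p^e)_{\mathfrak m}$. If $\lambda(H_{\mathfrak l})$ is not a progression with ratio $\ell$, then $\mathrm{Frob}_{\mathfrak l}$ commutes with $\Gamma$ on $H$.*

Proof: We put $\Lambda=\mathbb Z/p^e$ and may assume that $H\ne0$. By dévissage $\lambda$ occurs in $H^1(X,\mathbb F)$, so it is of theta type. By Chebotarev's theorem there is then a second good prime $\mathfrak l'$, with $\ell'\neq\ell$, which satisfies the same assumption as $\mathfrak l$.

*Step 1:* Let $W\subseteq\mathbb F_\ell^n$ be a plane and $P$ its stabilizer. Prop. 3.3 for $\mathcal W=\{W\}$, applied to $\varphi^{-1}c$, says that
$$\xi_1^*c=y_0^*(\varphi c)+\ell\,y_W^*(\varphi^{-1}c)\qquad\text{for all }c\in H .$$
The maps $\xi_1^*$, $y_0^*$ and $y_W^*$ come from Hecke correspondences defined over $M$, so they commute with $\Gamma$. The same identity therefore holds with $\varphi':=\sigma\varphi\sigma^{-1}$ in place of $\varphi$, for any $\sigma\in\Gamma$. Subtracting gives
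$$y_0^*b=y_W^*b',\qquad b:=(\varphi-\varphi')c,\quad b':=\ell(\varphi'^{-1}-\varphi^{-1})c .$$
Since $S$ commutes with $\Gamma$, it suffices to show that $b=0$.

*Step 2:* Let $\Pi^j$ be the direct limit of the groups $H^j(\,\cdot\,,\Lambda)$ as the level at $w$ shrinks. It is a smooth representation of $GL_n(E_w)=GL_n(\mathbb Q_\ell)$.

The image of $b$ in $\Pi^1$ is fixed by $K_0:=GL_n(\mathbb Z_\ell)$. By Step 1 it is also fixed by $gK_0g^{-1}$, where $g$ lies in the double coset defining $U_2$. As $n\geq3$, these groups are the stabilizers of two lattices which are not homothetic. They therefore generate the group $G^0$ of all matrices whose determinant is a unit.

On the $G^0$-invariants of $\Pi^1$ the infinite cyclic group $GL_n(\mathbb Q_\ell)/G^0$ acts. For a suitable generator $z_0$ we have $U_j={n\brack j}z_0^j$ there. By Gauss's binomial formula,
$$H_{\mathfrak l}(t)=\prod_{s=0}^{n-1}(t-\ell^sSz_0)$$
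on these invariants. By Lemma 5.1 the class $a_{\mathfrak l}b$ maps to zero in $\Pi^1$.

*Step 3:* By the Hochschild–Serre spectral sequence, the kernel of $H^1(X,\Lambda)\to\Pi^1$ is $H^1(K_0,\Pi^0)$, compatibly with $\mathbb T_{\mathfrak l'}$. The prime $\mathfrak l'$ remains good for all the levels involved. Thm. 3.4 in degree zero shows that $\Pi^0$ satisfies the hypothesis of Lemma 5.1 at $\mathfrak l'$, with $z=\mathrm{Frob}_{\mathfrak l'}$. Hence $a_{\mathfrak l'}$ annihilates $\Pi^0$, and $a_{\mathfrak l'}a_{\mathfrak l}b=0$. Both factors act invertibly on $H$, so $b=0$.

**Theorem 5.3:** *Let $\lambda$ occur in $H^1(X,\mathbb F)$, and suppose that $\rho_\lambda$ is not a twist of $1\oplus\varepsilon^{-1}\oplus\dots\oplus\varepsilon^{1-n}$ by a character. Then $\Gamma$ acts on $H^1(X,\mathbb Z/p^e)_{\mathfrak m}$ through an abelian quotient, for every $e\geq 1$.*

Proof: Let $\Gamma'$ be the set of those $g\in\Gamma$ for which the characteristic polynomial of $\rho_\lambda(g)$ is not a progression with ratio $\varepsilon(g)^{-1}$. By Prop. 5.2 and Chebotarev's theorem, every element of $\Gamma'$ acts centrally. A group which is cyclic modulo its centre is abelian. It therefore suffices to show that the subgroup generated by $\Gamma'$ contains $\Gamma_1$.

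Suppose first that $\chi\ne\psi$ on $\Gamma_1$. Then $\Gamma'$ contains every $g\in\Gamma_1$ with $\chi(g)\neq\psi(g)$. These elements form the complement of a proper subgroup of $\Gamma_1$, so they generate $\Gamma_1$.

Otherwise $\rho_\lambda\otimes\psi^{-1}$ is a sum of powers of $\varepsilon$. Let $g$ be any element which generates $\Gamma/\Gamma_1$. A sum of powers of $\varepsilon$ is determined by the eigenvalues of $g$. So if $g$ were not in $\Gamma'$, then $\rho_\lambda$ would be of the excluded form. Hence $\Gamma'$ contains a full coset of $\Gamma_1$, which finishes the proof.

*Remark 5.4:* The same argument reproves the result of [MR] that $\Gamma$ acts on $H^1(X,\mathbb Q_p)$ through an abelian quotient. The identity of Step 1 passes to the limit, and rational cohomology injects under pull back. So one only has to exclude nonzero $G^0$-invariant classes. On these, $(Sz_0)^n=S^nU_n$ has finite order. By Thm. 3.4 every eigenvalue of $\mathrm{Frob}_{\mathfrak l}$ on them would then be a root of unity times an integral power of $\ell$. This contradicts Weil's theorem that these eigenvalues have absolute value $\ell^{1/2}$.
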